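# Soliton resolution for the Abraham model without the Wiener condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Abraham model couples a rigid radial charge ρ to the Maxwell field. Its long-time behaviour has been understood only for small charge or under the Wiener condition that ρ̂ has no zeros. That condition already fails for a uniformly charged ball. We show that the only obstruction to relaxation is the vanishing of ρ̂ on an entire progression of radii ν, 2ν, 3ν, …. For every other ρ and every mass, each finite-energy solution is asymptotically a soliton plus a free wave in the global energy norm. For the exceptional ρ, the only further limit states are time-periodic, and we prove that periodic solutions do occur. The proof combines a delay-and-splitting argument, resembling that of Lasiecka and Webster for flow–structure systems, with a new rigidity theorem for radiationless motion.

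## 1. Introduction

### 1.1 The model

Let $m>0$. Let $\rho\in L^2(\mathbb R^3)$ be real, radial, nonzero and supported in $|x|\le R$. The Abraham model is

$$\partial_tE=\operatorname{curl}B-\rho(x-q)v,\quad \partial_tB=-\operatorname{curl}E,\quad \operatorname{div}E=\rho(x-q),\quad \operatorname{div}B=0, \tag{1}$$

$$\dot p=f-\nabla V(q)+v\times B_{\rm ex}(q),\qquad f=\int\rho(x-q)(E+v\times B)\,dx. \tag{2}$$

Here $v=\dot q$, $p=m\gamma v$ and $\gamma=(1-|v|^2)^{-1/2}$. A *solution* consists of $F=(E,B)\in C(\mathbb R;L^2)$ and $q\in C^2$, with (1) holding in distributions. No further decay or smoothness of the field is assumed. Unlabelled norms are $L^2$ norms.

The external force is *admissible* if $V\in C^2$ is bounded below, $B_{\rm ex}\in C^1$, and $\nabla V$, $B_{\rm ex}$ and their first derivatives are bounded on each set $\{V\le c\}$. The *free model* is the case $V=0$, $B_{\rm ex}=0$. It has the solitons $q=q_0+vt$, $F=F_v(\cdot-q)$ for $|v|<1$, where

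$$E_v=-\nabla\phi_v+v\,(v\cdot\nabla\phi_v),\qquad B_v=v\times E_v,\qquad \hat\phi_v(k)=\frac{\hat\rho(k)}{|k|^2-(k\cdot v)^2}. \tag{3}$$

We use $\hat g(k)=\int e^{-ik\cdot x}g\,dx$. We write $\mathcal H_0$ for the divergence-free pairs in $L^2$ and $\mathcal U(t)$ for the free Maxwell group on $\mathcal H_0$.

The problem, which goes back to Abraham, is whether radiation forces $\ddot q\to0$, and whether every solution resolves into a soliton and a free wave.

### 1.2 Previous results

* **Wiener condition.** Assume that $\hat\rho$ has no real zeros, and that the initial fields are smooth and decay pointwise. Komech, Spohn and Kunze [KSK] proved relaxation for a scalar field, and Komech and Spohn [KS] for the Maxwell field. Imaikin, Komech and Mauser [IKM] proved attraction to solitons in local energy seminorms.
* **Near a soliton.** Under the Wiener condition, Imaikin, Komech and Spohn [IKS2] obtained asymptotics in the global norm for data close to a soliton. They assume that the moments of $\rho$ vanish up to order four.
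* **Small charge.** Scattering for weak coupling was proved in [IKS1], and for all finite-energy data by Germain [Ge].
* **Failure of the Wiener condition.** The uniform ball and the uniform shell both violate it, so periodic bound states cannot be dismissed [AK]. Schott [Sc] found radiationless periodic motions of the shell; see also [BW, Go]. Germain [Ge] records the existence of periodic solutions of the Abraham model as an old speculation without rigorous proof. Kunze studied the instability of linearized periodic motions in the scalar model [Ku1]. He also weakened the Wiener condition for a spinning charge whose centre is fixed [Ku2].

See [Sp, KK] for surveys. The recent works [A, B] concern a spinning charge, with fixed centre or near a soliton in two dimensions. I know of no earlier relaxation theorem for a moving charge of arbitrary strength whose form factor has zeros away from the origin.

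### 1.3 New results

Let $a(s)=\int_{x_1=s}\rho\,dS$. This function is even and supported in $[-R,R]$, and $\hat\rho(k)=\hat a(|k|)$. Writing $\rho$ also for the radial profile, we have $a'(s)=-2\pi s\rho(|s|)\in L^2$.

**Definition.** The density $\rho$ is *resonant* if there is $\nu>0$ such that $\hat a(n\nu)=0$ for all integers $n\ge1$.

The convolution of a uniform spherical shell with a radial density is resonant. Resonance is very restrictive, since it forces $\sum_j a'(s+2\pi j/\nu)=0$ almost everywhere.

For example, suppose the profile is continuous on $[0,R]$ and $\rho(R)\ne0$. Then $a'$ has exactly two jumps, and they are equal, so they cannot cancel in this sum. Every such $\rho$ is nonresonant, **including the uniform ball**. Every $\rho$ satisfying the Wiener condition is also nonresonant.

**Theorem 1 (soliton resolution).** For every solution of the free model there is $\Phi_+\in\mathcal H_0$ with the following properties.

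(a) Suppose that $\rho$ is nonresonant, or that $m\ge\frac13\int|x|^2\rho^2dx$. Then, as $t\to\infty$, we have $\ddot q(t)\to0$, $v(t)\to v_+$ with $|v_+|<1$, and

$$\|F(t)-F_{v_+}(\cdot-q(t))-\mathcal U(t)\Phi_+\|\to0 .$$

(b) For arbitrary $\rho$ and $m$, every sequence $t_n\to\infty$ has a subsequence along which

$$\big((F(t_n)-\mathcal U(t_n)\Phi_+)(\cdot+q(t_n)),\ v(t_n)\big)$$

converges in $L^2\times\mathbb R^3$ to the initial value of a soliton or of a time-periodic solution.

Part (a) covers both classical regimes. In the Wiener regime it gives global convergence for all finite-energy data. In the small-charge regime it gives an explicit threshold that does not depend on the data.

**Theorem 2 (sharp criterion).** Fix $\rho$ and $m$. The following are equivalent.

1. $\rho$ is nonresonant.
2. For every admissible external force, every solution satisfies $\ddot q(t)\to0$.

In that case $\|F(t)-F_{v(t)}(\cdot-q(t))-\mathcal U(t)\Phi_+\|\to0$ for some $\Phi_+\in\mathcal H_0$. If also $V\to\infty$ at infinity, then $v(t)\to0$ and $\nabla V(q(t))\to0$.

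**Theorem 3 (periodic solutions).** For every $m>0$ there is a radial $0\le\rho\in C_c^\infty$ for which the free model has a time-periodic solution in which the charge moves on a circle.

The main new ingredient is a kinematic statement. Consider a $C^1$ motion with $\sup|v|<1$. For $\omega\in S^2$, let $P_\omega$ be the projection onto $\omega^\perp$, and put

$$\theta_\omega(t)=t-\omega\cdot q(t),\qquad Y(v,\omega)=\frac{P_\omega v}{1-\omega\cdot v},\qquad u_\omega(\theta_\omega(t))=Y(v(t),\omega).$$

The last formula defines $u_\omega$, because $\theta_\omega$ is strictly increasing. The far field in direction $\omega$ is proportional to $(a*u_\omega)'$. A motion defined on all of $\mathbb R$ is *radiationless* if $(a*u_\omega)'=0$ for every $\omega$.

**Theorem 4 (rigidity).** Let $\rho$ be any nonzero, real, radial, compactly supported finite measure. Let $q\in C^1(\mathbb R;\mathbb R^3)$ be radiationless, with $\sup|\dot q|<1$. Then either $\dot q$ is constant, or $q$ is periodic and $\rho$ is resonant.

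The converse is essentially Schott's observation. If $\hat a(n\nu)=0$ for all $n\ge1$ and $q$ has period $2\pi/\nu$, then $u_\omega$ has the same period, so $q$ is radiationless.

### 1.4 Method

Lasiecka and Webster [LW] studied a nonlinear plate coupled to an undamped wave field in three dimensions. Their method has three parts.

1. Huygens' principle reduces the structure to a system with finite delay.
2. With the nonlinear coefficients frozen along the solution, the dynamics splits into a decaying part that carries the rough data and a regular part with zero data.
3. A finite dissipation integral identifies the limit states of the structure, and the delay formula lifts this to strong convergence of the field.

Section 3 has a similar structure for the Abraham model. The rough part now decays only as seen from the particle. The dissipation integral is the radiated energy, as in [KSK], and the comoving soliton is subtracted as in [Sp, Ge].

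In [LW], mechanical damping makes the limit states stationary. Here there is no damping, and the limit states are only radiationless. Theorem 4, proved in Section 4, supplies the missing step.

## 2. Existence and conservation laws

Solutions exist for all finite-energy data that satisfy the constraints. Given $v\in C([0,1];\mathbb R^3)$ with $|v|\le1$, define $q$ by integration, $F$ by Duhamel's formula, and $p$ by integrating (2). The map $v\mapsto p/\sqrt{m^2+|p|^2}$ is continuous and has equi-Lipschitz image. Schauder's theorem gives a solution on $[0,1]$, and we iterate in both time directions. Uniqueness is known for smooth $\rho$ [KS] and is not used below.

Duhamel's formula gives $\frac{d}{dt}\frac12\|F\|^2=-f\cdot v$. Hence $m\gamma+V(q)+\frac12\|F\|^2$ is conserved. Along every solution it follows that

$$|v|\le\bar v<1,\qquad \sup_t\|F(t)\|<\infty,\qquad \sup_t|\dot v(t)|<\infty. \tag{4}$$

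Let $\mathsf S=E\otimes E+B\otimes B-\frac12|F|^2I$. For $X\in C_c^\infty(\mathbb R^3;\mathbb R^3)$, solutions of (1) satisfy

$$\frac d{dt}\int X\cdot(E\times B)=-\int\mathsf S:\nabla X-\int\rho(x-q)\,X\cdot(E+v\times B). \tag{5}$$

This is the usual momentum balance for smooth fields. It extends to $L^2$ fields by mollifying the fields and sources in $x$.

Let $\zeta$ be a cutoff equal to 1 near 0. Take $X=e\,\zeta(x/L)$ with $e\in\mathbb R^3$, and let $L\to\infty$. This shows that $p+\int E\times B$ is conserved in the free model, and that $\int E\times B$ is conserved for free waves.

**Lemma 5.** If the free model has a time-periodic solution with $v\not\equiv0$, then $m<\frac13\int|x|^2\rho^2dx$.

*Proof.* Write $\langle\cdot\rangle$ for the mean over a period. Take $X=x\,\zeta(x/L)$ in (5), average, and let $L\to\infty$. Since $\operatorname{tr}\mathsf S=-\frac12|F|^2$, we get

$$\Big\langle\tfrac12\|F\|^2-q\cdot f-\int\rho(y)\,y\cdot(E+v\times B)(q+y)\,dy\Big\rangle=0 .$$

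Let $E_C$ be the Coulomb field of $\rho$. The same identity for the charge at rest gives $\int\rho\,y\cdot E_C=\frac12\|E_C\|^2$.

The radial field $\rho(y)y$ is curl-free, and $E(q+\cdot)-E_C$ is divergence-free. Therefore $\int\rho\,y\cdot E(q+y)\,dy=\frac12\|E_C\|^2\le\frac12\|E\|^2$. Also $-\langle q\cdot f\rangle=-\langle q\cdot\dot p\rangle=\langle p\cdot v\rangle$. Hence

$$\big\langle m\gamma|v|^2\big\rangle\le\big\langle\|B\|\,\|\rho\,y\times v\|-\tfrac12\|B\|^2\big\rangle\le\tfrac12\big\langle\|\rho\,y\times v\|^2\big\rangle=\tfrac13\big\langle|v|^2\big\rangle\int|y|^2\rho^2dy .$$

Since $\gamma>1$ wherever $v\neq0$, the claim follows. ∎

## 3. Splitting and delay representation

### 3.1 The translation representation

We use the translation representation of Lax and Phillips [LP]. Let $\mathcal K$ be the space of real $g\in L^2(\mathbb R\times S^2;\mathbb R^3)$ with $\omega\cdot g(s,\omega)=0$. Put $\kappa=(8\pi^2)^{-1/2}$. Define $\mathcal RF\in\mathcal K$ through its Fourier transform in $s$:

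$$\widehat{\mathcal RF}(r,\omega)=i\kappa r\big(P_\omega\hat E(r\omega)-\omega\times\hat B(r\omega)\big),\qquad r\in\mathbb R .$$

For $r>0$, call the bracket $\alpha(r\omega)$. Then $\overline{\alpha(-r\omega)}=P_\omega\hat E(r\omega)+\omega\times\hat B(r\omega)$. So transverse functions $\alpha$ correspond bijectively to real divergence-free pairs. By Plancherel's theorem and the parallelogram law, $\mathcal R:\mathcal H_0\to\mathcal K$ is unitary. It vanishes on $\mathcal H_0^\perp$.

Take Fourier transforms in (1). Given the two constraints, the longitudinal part of the evolution equations holds automatically. The transverse part is equivalent to

$$(\partial_t+\partial_s)\mathcal RF=-\kappa\,a'(s-\omega\cdot q)P_\omega v .$$

In particular, $\mathcal U(t)$ becomes translation by $t$ in the variable $s$. From (3) one computes $\mathcal RF_v=-\kappa\,a(s)Y(v,\omega)$.

Define

$$D(t)=F(t)-F_{v(t)}(\cdot-q(t))\in\mathcal H_0,\qquad d(t;\theta,\omega)=(\mathcal RD(t))(t-\theta,\omega).$$

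Since $\dot\theta_\omega Y=P_\omega v$, the terms containing $a'$ cancel when we differentiate $d$. For a given trajectory, (1) is therefore equivalent to

$$\partial_td(t;\theta,\omega)=\kappa\,a(\theta-\theta_\omega(t))\,\frac d{dt}Y(v(t),\omega). \tag{6}$$

The field $F_v$ is odd and $\rho$ is even, so $F_v$ exerts no force. Thus $f\cdot e$ is the inner product of $D(t)(\cdot+q)$ with $(\rho e,\rho\,e\times v)$. The image of this pair under $\mathcal R$ is $\kappa a'(s)(P_\omega e-\omega\times(e\times v))$. Hence

$$f(t)=\kappa\int_{S^2}\!\int_{-R}^Ra'(s)\big[(1-\omega\cdot v)\,d+(v\cdot d)\,\omega\big]\,ds\,d\omega,\qquad d=d(t;\theta_\omega(t)-s,\omega). \tag{7}$$

For $\Phi\in\mathcal H_0$, the image of $(\mathcal U(t)\Phi)(\cdot+q(t))$ is $\mathcal R\Phi(s-\theta_\omega(t),\omega)$. Since $\theta_\omega(t)\to\infty$ uniformly in $\omega$,

$$(\mathcal U(t)\Phi)(\cdot+q(t))\rightharpoonup0\quad\text{weakly in }L^2. \tag{8}$$

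### 3.2 The field attached to a velocity history

Put $t_*=2R/(1-\bar v)$. The delay phase space is

$$\mathcal X=\{\eta\in C([-t_*,0];\mathbb R^3):|\eta|\le\bar v\}.$$

Write $v^t=v(t+\cdot)\in\mathcal X$ and define

$$W[v^t](s,\omega)=-\kappa\,\mathbf 1_{|s|\le R}\int_{-2R}^0a'(s+\sigma)\big[u_\omega(\theta_\omega(t)+\sigma)-u_\omega(\theta_\omega(t))\big]\,d\sigma. \tag{9}$$

Because $\dot\theta_\omega\ge1-\bar v$, the bracket depends only on $v^t$. It depends continuously on $v^t$, uniformly in $(\sigma,\omega)$. So (9) defines a continuous map $W:\mathcal X\to\mathcal K$. Hence

$$\Psi(\eta)=F_{\eta(0)}+\mathcal R^{-1}W[\eta]$$

is a continuous map $\mathcal X\to L^2$, and

$$\|\Psi(\eta)-F_{\eta(0)}\|\le C\sup|\eta-\eta(0)|. \tag{10}$$

For $C^1$ velocities, integration by parts gives

$$W[v^t](s,\omega)=\kappa\,\mathbf 1_{|s|\le R}\int_{-2R}^0a(s+\sigma)\,u_\omega'(\theta_\omega(t)+\sigma)\,d\sigma. \tag{11}$$

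**Proposition 6.** Consider any solution, with any $\rho$ and any admissible force.

(i) There is $\Phi_+\in\mathcal H_0$ such that

$$\|F(t)-\mathcal U(t)\Phi_+-\Psi(v^t)(\cdot-q(t))\|\to0 .$$

(ii) Every sequence $t_n\to\infty$ has a subsequence along which $q(t_n+\cdot)-q(t_n)$ converges in $C^1_{\rm loc}(\mathbb R)$. Every such *limit motion* is radiationless.

*Proof.* Freeze the trajectory in (6) and split $d(t)=z+w(t)$. The part $z=d(0)$ carries the initial field. The part with zero data is

$$w(t;\theta,\omega)=\kappa\int_{\theta_\omega(0)}^{\theta_\omega(t)}a(\theta-\sigma)u_\omega'(\sigma)\,d\sigma .$$

Let $w_\infty$ be the same integral with upper limit $\infty$. It is well defined because $a$ has compact support. For $t\ge t_*$, the support of $a$ and formula (11) give the exact decomposition

$$w(t;\theta,\omega)=w_\infty(\theta,\omega)\mathbf 1_{\theta<\theta_\omega(t)-R}+W[v^t](\theta_\omega(t)-\theta,\omega). \tag{12}$$

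The two terms live on disjoint sets. Inserted into (7), this turns (2) into an equation with delay $t_*$, forced by a contribution from $z$ that tends to zero.

By (4), $\|w(t)\|\le\|D(t)\|+\|D(0)\|\le C$. Monotone convergence in (12) gives $w_\infty\in\mathcal K$. Define $\Phi_+$ by $\mathcal R\Phi_+(-\theta,\omega)=(z+w_\infty)(\theta,\omega)$. By (12), the norm in (i) equals $\|w_\infty\mathbf 1_{\theta\ge\theta_\omega(t)-R}\|$, which tends to zero.

Compactness in (ii) follows from (4) and the Arzelà–Ascoli theorem. For $\theta>\theta_\omega(0)+R$ we have $w_\infty=\kappa\,a'*u_\omega$. This gives the finite dissipation integral

$$\int_{S^2}\int_{\theta_\omega(0)+R}^\infty|a'*u_\omega|^2\,d\theta\,d\omega<\infty. \tag{13}$$

Let $q_*$ be a limit motion and let $u^*_\omega$ be its associated functions. Then $u_\omega(\theta_\omega(t_n)+\theta)\to u^*_\omega(\theta)$ locally uniformly in $(\theta,\omega)$. By (13), $a'*u_\omega^*=0$ almost everywhere. This function is continuous in $(\theta,\omega)$, so it vanishes everywhere. ∎

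## 4. Proof of the rigidity theorem

In this section $a$ is a nonzero finite measure supported in $[-R,R]$, and $q$ is radiationless with nonconstant velocity. We must show that $q$ is periodic and $\rho$ is resonant.

We use the following classical results.

* **Holmgren's theorem** [H, Theorem 8.6.8]. Let $X_1\subset X_2\subset\mathbb R^4$ be open and convex. Suppose every hyperplane $t-\omega\cdot x=c$, $|\omega|=1$, that meets $X_2$ also meets $X_1$. Then a distribution solving the wave equation in $X_2$ and vanishing in $X_1$ vanishes in $X_2$.
* **The theorems of Cohen and Rosenthal** [C, R]; see also [KL]. Let $\Lambda\subset\mathbb R$ be locally finite. Suppose $\mathbf 1_\Lambda$ is the Fourier transform of a finite measure on the Bohr compactification $b\mathbb R$. By Cohen's theorem, $\Lambda$ lies in the coset ring of $\mathbb R$. By Rosenthal's theorem, $\Lambda$ then differs by a finite set from a finite union of two-sided arithmetic progressions.
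* **The Skolem–Mahler–Lech theorem** [L]. For complex $\xi_j$ and nonzero complex $z_j$, the set of $n\ge1$ with $\sum_{j=1}^J\xi_jz_j^n=0$ is eventually periodic.

### Step 0. Functions with spectrum in the zero set

Put

$$Z=\{k\in\mathbb R:k\hat a(k)=0\},\qquad \mathcal V=\{g\in L^\infty(\mathbb R):(a*g)'=0\}.$$

For a set $S\subset\mathbb R$, put

$$\mathcal N_S(K)=\int_1^K\#(S\cap[-r,r])\,\frac{dr}r .$$

Let $\mu\neq0$ be a finite measure supported in an interval of length $\ell$. After a translation, $|\hat\mu(z)|\le Ce^{\ell|\operatorname{Im}z|/2}$. By Jensen's formula, any set $S$ of real zeros of $\hat\mu$ satisfies

$$\mathcal N_S(K)\le\ell K/\pi+O(\log K). \tag{14}$$

In particular, $\mathcal N_Z(K)\le2RK/\pi+O(\log K)$, and so $\#(Z\cap[-K,K])\le C(1+K)$.

Every $g\in\mathcal V$ has an expansion

$$g=\sum_{k\in Z}c_ke^{ikt}\quad\text{in }\mathcal S',\qquad\sup_k|c_k|<\infty. \tag{15}$$

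To see this, note that $\hat g$ is supported in $Z$. For $k\in Z$, choose $\varphi_k$ with $\hat\varphi_k\in C_c^\infty$ equal to 1 near $k$ and with support meeting $Z$ only at $k$. Then $\varphi_k*g$ is bounded and has spectrum in $\{k\}$, so it equals $c_ke^{ikt}$. Thus $\hat g=2\pi\sum c_k\delta_k$ locally.

Now test $g$ against $n^{-1}\psi(t/n)e^{-ikt}$, where $\hat\psi\in C_c^\infty$, $\hat\psi(0)=1$ and $n$ is large. This gives $|c_k|\le\|\psi\|_1\|g\|_\infty$. The counting bound on $Z$ then gives convergence in $\mathcal S'$. We set $c_k=0$ for $k\notin Z$.

### Step 1. The motion is bounded

A related confinement statement appears in the physics literature [P].

Take two distinct values $v_1,v_2$ of $v$ and a direction $\omega_0$ orthogonal to both. Then $Y(v_i,\omega_0)=v_i$, so $u_{\omega_0}$ is not constant. Let $c_k(\omega)$ be the vector coefficients of $u_\omega$ in (15). There is $k\ne0$ with $c_k(\omega_0)\neq0$.

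Evaluate $\varphi_k*u_\omega$ at $\theta_\omega(t)$ and change variables:

$$c_k(\omega)e^{ik(t-\omega\cdot q(t))}=\int\varphi_k\big(t-\tau-\omega\cdot(q(t)-q(\tau))\big)P_\omega v(\tau)\,d\tau .$$

We have $|q(t)-q(\tau)|\le\bar v|t-\tau|$ with $\bar v<1$, and $\varphi_k$ is a Schwartz function. So the right side is bounded in $C^1(S^2)$, uniformly in $t$. Taking $t=0$ shows that $c_k\in C^1(S^2)$. Differentiating in $\omega$ for general $t$ gives

$$|k|\,|c_k(\omega)|\,|P_\omega q(t)|\le C .$$

Apply this at two nonparallel directions near $\omega_0$. We obtain $|q|\le L$ for some $L>0$.

### Step 2. Every function of the position lies in $\mathcal V$

We prove that

$$G\circ q\in\mathcal V\quad\text{for every bounded Borel function }G\text{ on }\{|x|\le L\}. \tag{16}$$

For a Schwartz function $\varphi$, introduce the retarded potentials of a *point* charge, averaged in time:

$$(A_0^\varphi,A^\varphi)(x,t)=\int\frac{\varphi(t-\tau-|x-q(\tau)|)}{4\pi|x-q(\tau)|}\,(1,v(\tau))\,d\tau,\qquad B^\varphi=\operatorname{curl}A^\varphi .$$

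For $|x|>L$ these are smooth solutions of the wave equation.

**(a) If $\varphi=a*\chi'$ with $\chi\in\mathcal S$, then $B^\varphi=0$ for $|x|>4L$.**

By density we may assume $\hat\chi\in C_c^\infty$. We use an expansion of Atkinson–Wilcox type [W].

First let $\varphi$ be any function with $\hat\varphi\in C_c^\infty$. It is entire, and it decays rapidly with all its derivatives in horizontal strips. Put

$$Q=(1-2\varepsilon\,\omega\cdot q+\varepsilon^2|q|^2)^{1/2},\qquad \vartheta=\theta-\tau+(1-Q)/\varepsilon,$$

where $q=q(\tau)$. Then

$$\varepsilon^{-1}B^\varphi(\omega/\varepsilon,\theta+1/\varepsilon)=-\frac1{4\pi}\int\Big(\frac{\varphi'(\vartheta)}{Q^2}+\frac{\varepsilon\varphi(\vartheta)}{Q^3}\Big)(\omega-\varepsilon q)\times v\,d\tau .$$

The right side is holomorphic in $|\varepsilon|<1/(4L)$. It is uniformly bounded there, as is each of its $(\theta,\omega)$-derivatives. Write it as $\sum_{n\ge0}b_n^\varphi(\theta,\omega)\varepsilon^n$. Each coefficient is bounded, and

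$$b_0^\varphi=-\frac1{4\pi}\,\omega\times(\varphi'*u_\omega).$$

Substitute $rB^\varphi=\sum b_n^\varphi(t-r,\omega)r^{-n}$ into the wave equation. This gives

$$2(n+1)\,\partial_\theta b^\varphi_{n+1}=-\big(n(n+1)+\Delta_{S^2}\big)b^\varphi_n .$$

Now take $\varphi=a*\chi'$. Since $q$ is radiationless, $b_0^\varphi=0$. If $b_n^\varphi=0$, then $b_{n+1}^\varphi$ is independent of $\theta$. It is also the $\theta$-derivative of the bounded function $b_{n+1}^{a*\chi}$, so it is zero. Induction proves (a).

From now on let $\chi\in C_c^\infty$ and $\varphi=a*\chi'$, with $\operatorname{supp}\varphi\subset[-R',R']$. The potentials, their first spatial derivatives, and all time derivatives of these lie in $L^1_{\rm loc}(\mathbb R^4)$. This follows from Fubini's theorem and the local integrability of $|x|^{-2}$. Moreover,

$$\partial_tA^\varphi_0+\operatorname{div}A^\varphi=0,\qquad(\partial_t^2-\Delta)A^\varphi=J:=\int\varphi(t-\tau)v(\tau)\,\delta(x-q(\tau))\,d\tau. \tag{17}$$

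The first identity holds because its integrand is a total $\tau$-derivative.

**(b) $B^\varphi=0$ almost everywhere in $\mathbb R^4$.**

The set $q(\mathbb R)$ is Lebesgue null. Fix $x_0\notin q(\mathbb R)$ and $t_0\in\mathbb R$. Put $\ell=|x_0|+4L+2$ and

$$\Gamma=\{q(\tau):|\tau-t_0|\le\ell+1+R'\}.$$

The radial projection of $\Gamma$ from $x_0$ is a Lipschitz curve in $S^2$, so it does not cover $S^2$. Hence some segment $[x_0,x_1]$ of length $\ell$ misses $\Gamma$. Its $\delta$-neighbourhood also misses $\Gamma$ for some $\delta\in(0,1)$. Set

$$X_0=\{|x-x_0|<\delta,\ |t-t_0|<1\},\qquad X_1=\{|x-x_1|<\delta,\ |t-t_0|<\ell+1\}.$$

Let $X_2$ be the convex hull of $X_0\cup X_1$. In $X_2$ we have $J=0$, so $B^\varphi$ solves the wave equation there. By (a), it vanishes in $X_1$.

The range of each function $t-\omega\cdot x$ on $X_0$ is contained in its range on $X_1$. The same is therefore true of its range on $X_2$. By Holmgren's theorem, $B^\varphi=0$ near $(x_0,t_0)$. This proves (b).

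**(c) Conclusion.**

Since $B^\varphi\in L^1_{\rm loc}$, it is zero as a distribution. By (17),

$$J=\partial_t^2A^\varphi+\nabla\partial_tA_0^\varphi+\operatorname{curl}B^\varphi=\partial_t^2A^\varphi+\nabla\partial_tA_0^\varphi\in L^1_{\rm loc}.$$

But $J$ is a measure carried by the null set $q(\mathbb R)\times\mathbb R$. Therefore $J=0$.

Test $J$ in $x$ against $\nabla G$, with $G$ smooth. We get $a*\chi'*(G\circ q)'=0$ for every $\chi\in C_c^\infty$. So the bounded function $a*(G\circ q)$ is affine, hence constant.

For fixed $t,t'$, the difference $a*(G\circ q)(t)-a*(G\circ q)(t')$ is the integral of $G$ against a finite signed measure. That measure annihilates smooth functions, so it is zero. This proves (16).

### Step 3. Almost every superlevel set is periodic

Let $h$ be a nonconstant coordinate of $q$. Call $y\in(\inf h,\sup h)$ *good* if it is a regular value of $h$ and

$$\liminf_{n\to\infty}\frac1n\,\#\{t\in[-n,n]:h(t)=y\}<\infty .$$

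The integral over $y$ of this cardinality is $\int_{-n}^n|h'|\le2n$. By Fatou's lemma and Sard's theorem, almost every $y$ is good.

Fix a good $y$. By (16), $g_y=\mathbf 1_{\{h>y\}}$ lies in $\mathcal V$. The level set $\{h=y\}$ is nonempty and locally finite. Let $\xi=\operatorname{sign}h'$ on this set and $\xi=0$ elsewhere. Then

$$g_y'=\sum_t\xi(t)\delta_t=\sum_{k\in Z}ikc_ke^{ikt}. \tag{18}$$

We now follow the use of Cohen's theorem by Meyer [M] and by Kolountzakis and Lagarias [KL]. Take $\psi\in C_c^\infty(-1,1)$ with $\psi(0)=\int\psi=1$. Test (18) against $n^{-1}\psi(t/n)e^{-ikt}$ and let $n\to\infty$. The right side tends to $ikc_k$. Since $y$ is good, it follows that $\sup_k|kc_k|<\infty$.

As $\delta\to0$, we have at every point $t$

$$\sum_{k\in Z}ikc_k\,\delta\,\hat\psi(\delta k)\,e^{ikt}=\big(g_y'*\psi(\cdot/\delta)\big)(t)\longrightarrow\xi(t).$$

By the counting bound on $Z$, the coefficients on the left are bounded in $\ell^1$, uniformly for $\delta\le1$. Regard them as measures on $b\mathbb R$ and take a weak-* cluster point. This shows that $\xi$ is the Fourier transform of a finite measure on $b\mathbb R$.

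The same is then true of $(\xi^2\pm\xi)/2$, the indicators of the sets $\Lambda_y^\pm=\{\xi=\pm1\}$. Each $\Lambda_y^\pm$ is therefore a finite union of arithmetic progressions, up to a finite set.

A nonzero finitely supported measure cannot have its Fourier transform supported in $Z$. So at least one progression occurs at each good level.

Let $y'\ne y$ be another good level. The two level sets are at distance at least $|y-y'|$. By Kronecker's theorem, progressions with incommensurable differences come arbitrarily close to each other, arbitrarily far out. Hence every progression at level $y$ is commensurable with a fixed progression at level $y'$.

The progressions at level $y$ thus have a common period $T$. The measure $g_y'(\cdot+T)-g_y'$ is finitely supported and has spectrum in $Z$, so it vanishes. Since $g_y$ is bounded, it is $T$-periodic almost everywhere.

### Step 4. The motion is periodic

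Keep $y$ and $T$ from Step 3, and put $\nu=2\pi/T$. Choose $\delta\in(0,T)$ so that each of $g_y$ and $1-g_y$ vanishes on an interval of length $\delta$.

Call a coset $\alpha+\nu\mathbb Z$ *heavy* if

$$\liminf_{K\to\infty}\mathcal N_{Z\cap(\alpha+\nu\mathbb Z)}(K)/K\ge\delta/\pi.$$

By Step 0, there are at most $2R/\delta$ heavy cosets.

*Claim.* Let $g\in\mathcal V$ vanish almost everywhere on $I+T\mathbb Z$, where $I$ is an interval of length $\delta$. If its coefficient $c_\alpha$ is nonzero, then $\alpha+\nu\mathbb Z$ is heavy.

To prove this, consider the uniformly bounded averages $n^{-1}\sum_{j=0}^{n-1}e^{-i\alpha jT}g(\cdot+jT)$. By (15), they converge in $\mathcal S'$ to the bounded function

$$\tilde g=\sum_{k\in\alpha+\nu\mathbb Z}c_ke^{ikt}.$$

This function vanishes on $I$, and $e^{-i\alpha t}\tilde g$ is $T$-periodic.

Restrict $\tilde g$ to the interval of length $T$ that begins with $I$. The restriction is supported in an interval of length $T-\delta$. Its Fourier transform equals $Tc_k$ at each $k\in\alpha+\nu\mathbb Z$. So this transform is not identically zero, and it vanishes on $(\alpha+\nu\mathbb Z)\setminus Z$. By (14),

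$$\mathcal N_{(\alpha+\nu\mathbb Z)\setminus Z}(K)\le(T-\delta)K/\pi+O(\log K).$$

Since $\mathcal N_{\alpha+\nu\mathbb Z}(K)=TK/\pi+O(\log K)$, the claim follows.

Let $\alpha_1,\dots,\alpha_N$ represent the heavy cosets, and let $G$ be continuous. By (16), the claim applies to both $(G\circ q)g_y$ and $(G\circ q)(1-g_y)$. Hence the spectrum of $G\circ q$ lies in the heavy cosets. If $S_T$ denotes translation by $T$, then

$$\prod_{j=1}^N(S_T-e^{i\alpha_jT})\,(G\circ q)=0. \tag{19}$$

Fix $t$ and put $x_n=q(t+nT)$ for $n\in\mathbb Z$. By (19), all sequences $(G(x_n))_n$ lie in one space of dimension $N$. So $x_n$ takes at most $N$ values.

Apply (19) to the coordinate functions. It shows that $N$ consecutive terms determine the sequence $(x_n)$ in both directions. There are at most $N^N$ such blocks, so $(x_n)$ has a period of at most $N^N$. This bound does not depend on $t$. Hence $q$ has period $(N^N)!\,T$.

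### Step 5. The charge is resonant

Now let $T$ be a period of $q$, and put $\nu=2\pi/T$. The mean of $g_y$ is strictly decreasing in $y\in(\min h,\max h)$. We can therefore choose a good $y$ for which this mean is irrational.

Let $t_1,\dots,t_J$ be the points of $\{h=y\}$ in $[0,T)$. By (18),

$$in\nu\,c_{n\nu}=\frac1T\sum_{j=1}^J\xi(t_j)e^{-in\nu t_j}.$$

By the Skolem–Mahler–Lech theorem, there is $M\ge1$ such that this sum, at $n=Ml$, either vanishes for all large $l$ or is nonzero for all large $l$.

In the first case it vanishes for all $l\in\mathbb Z$, because it satisfies a reversible linear recurrence in $l$. Then $M^{-1}\sum_{j=0}^{M-1}g_y(t+jT/M)$ is almost everywhere equal to the mean of $g_y$. This is impossible, since the average takes only rational values.

Hence there is $l_0\geq 1$ such that $Ml\nu\in Z$ for all $l\ge l_0$. In particular, $\hat a(n\,Ml_0\nu)=0$ for all $n\ge1$. Thus $\rho$ is resonant, and Theorem 4 is proved. ∎

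## 5. Long-time asymptotics

### Proof of Theorem 1(b)

Take $\Phi_+$ from Proposition 6. Pass to a subsequence along which $q_n=q(t_n+\cdot)-q(t_n)$ converges to a limit motion $q_*$, with velocity $v_*$. The fields

$$F_n(t)=\big(F(t_n+t)-\mathcal U(t_n+t)\Phi_+\big)(\cdot+q(t_n))$$

solve (1) with trajectory $q_n$. By Proposition 6(i) and the continuity of $\Psi$, they converge in $L^2$, locally uniformly in $t$, to

$$F_*(t)=\Psi(v_*^t)(\cdot-q_*(t)).$$

By (8), the force exerted by the free wave tends to zero. We can therefore pass to the limit in (1) and in the time-integrated form of (2). The limiting force is continuous, so $q_*\in C^2$ and $(F_*,q_*)$ solves the free model.

By Theorem 4, either $v_*$ is constant, or $q_*$ is periodic and $\rho$ is resonant. In the first case the limit is a soliton, by (10). In the second case $F_*$ is periodic too. ∎

### Proof of Theorem 1(a)

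Under either hypothesis, every limit motion has constant velocity. This follows from Theorem 4 if $\rho$ is nonresonant, and from the preceding proof and Lemma 5 otherwise. Hence $\sup|v^t-v(t)|\to0$. Proposition 6 and (10) give

$$F(t)=F_{v(t)}(\cdot-q(t))+\mathcal U(t)\Phi_++o(1)\quad\text{in }L^2. \tag{20}$$

The soliton field exerts no force. So (8) gives $f(t)\to0$, and thus $\ddot q\to0$.

It remains to show that $v$ converges. The set $\{F_v:|v|\le\bar v\}$ is compact in $L^2$. By (8), the cross terms therefore tend to zero when (20) is inserted into the conserved energy and momentum. Hence the quantities

$$\mathcal E(v)=m\gamma+\tfrac12\|F_v\|^2,\qquad\mathcal P(v)=m\gamma v+\int E_v\times B_v$$

converge along $v=v(t)$.

By Section 3.1,

$$\|F_v\|^2=\|E_C\|^2+2\pi\kappa^2\|a\|^2\,|v|^2\int_{-1}^1\frac{1-\mu^2}{(1-|v|\mu)^2}\,d\mu .$$

This is a power series in $|v|$ with nonnegative coefficients. So $\mathcal E$ is strictly increasing in $|v|$, and $|v(t)|$ converges.

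By rotational symmetry, $\int E_v\times B_v$ is parallel to $v$. Its inner product with $v$ is $\|B_v\|^2\ge0$. Thus $\mathcal P(v)$ points in the direction of $v$, and $|\mathcal P(v)|\ge m|v|$. If $\lim|v(t)|>0$, the direction of $v(t)$ therefore converges as well.

In all cases $v(t)\to v_+$, and (20) gives the result. ∎

### Proof of Theorem 2 for nonresonant $\rho$

By Proposition 6 and Theorem 4, every limit motion has constant velocity. As above, (20) holds and $f\to0$. Also $p(t+\tau)-p(t)\to0$ for each $\tau>0$.

Let $g(t)=-\nabla V(q)+v\times B_{\rm ex}(q)$. By (2), $\int_t^{t+\tau}g\to0$ for each $\tau$. By (4) and admissibility, $g$ is Lipschitz in $t$. Hence $\limsup|g|\le C\tau$ for every $\tau>0$. So $g\to0$, and therefore $\ddot q\to0$.

If $V\to\infty$ at infinity, then $q$ is bounded, so every limit motion is at rest. Thus $v\to0$, and $g\to0$ gives $\nabla V(q)\to0$. ∎

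## 6. Periodic solutions and sharpness

Suppose $\hat a(n\nu)=0$ for all $n\ge1$. For $0<\varepsilon<1/\nu$, put

$$q(t)=\varepsilon(\cos\nu t,\sin\nu t,0),\qquad F(t)=\Psi(v^t)(\cdot-q(t)).$$

This motion is radiationless, and $F$ is periodic with finite energy. To see that $F$ solves (1), consider

$$d(t;\theta,\omega)=\kappa\int_{-\infty}^{\theta_\omega(t)}a(\theta-\sigma)u_\omega'(\sigma)\,d\sigma,$$

which solves (6). It vanishes for $\theta>\theta_\omega(t)+R$ because of the support of $a$. It vanishes for $\theta<\theta_\omega(t)-R$ because the motion is radiationless. By (11), it equals $W[v^t](\theta_\omega(t)-\theta,\omega)$, as required.

Formulas (7) and (9) are equivariant under orthogonal maps. So the force $f$ lies in the plane of the orbit and rotates with $q$. In particular, $f\cdot v$ is constant. It equals $-\frac d{dt}\frac12\|F\|^2$, which has mean zero. Therefore

$$f(t)=\lambda\,q(t)$$

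for a constant $\lambda=\lambda(\varepsilon)$. Since $\dot p=-m\gamma\nu^2q$, equation (2) with $B_{\rm ex}=0$ reduces to

$$\nabla V(q)=(\lambda+m\gamma\nu^2)\,q. \tag{21}$$

### End of the proof of Theorem 2

For any $m>0$, choose a smooth radial $V$ that tends to infinity and satisfies (21) on $|x|=\varepsilon$. This force is admissible. The resulting solution has $|\ddot q|\equiv\varepsilon\nu^2$. So statement 2 of the theorem fails for every resonant $\rho$. ∎

### Proof of Theorem 3

We need a density for which $\lambda<0$. Let $\beta\in C_c^\infty$ be a radial probability density supported in $|x|\le1$. Let $\rho$ be its convolution with the uniform probability measure on the sphere $|x|=\pi$.

If $\beta_1$ is the one-dimensional marginal of $\beta$, then $a=\frac1{2\pi}\mathbf 1_{[-\pi,\pi]}*\beta_1$. So $\rho$ is resonant with $\nu=1$.

As $\varepsilon\to0$, we have

$$u_\omega'(\theta_\omega(t)+\sigma)=P_\omega\ddot q(t+\sigma)+O(\varepsilon^2),$$

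uniformly in $t,\sigma,\omega$. Insert this into (11) and (7), and use $\kappa^2\int_{S^2}P_\omega\,d\omega=\frac1{3\pi}I$. With $\mathcal C=a*a$, we obtain

$$f(t)=\frac1{3\pi}\int_0^\infty\mathcal C'(\sigma)\,\ddot q(t-\sigma)\,d\sigma+O(\varepsilon^2).$$

Take the inner product with $q(t)/\varepsilon^2$ and integrate by parts:

$$\lambda=-\frac1{3\pi}\int_0^\infty\mathcal C'(\sigma)\cos\sigma\,d\sigma+O(\varepsilon)=\frac1{3\pi}\int_0^\infty\mathcal C''(\sigma)\sin\sigma\,d\sigma+O(\varepsilon).$$

Let $\beta_2=\beta_1*\beta_1$. This is an even probability density supported in $[-2,2]$, and

$$4\pi^2\,\mathcal C''(\sigma)=\beta_2(\sigma+2\pi)-2\beta_2(\sigma)+\beta_2(\sigma-2\pi).$$

The first term vanishes for $\sigma>0$. The third integrates to zero against $\sin\sigma$, because $\beta_2$ is even. Hence

$$\lambda=-\frac1{6\pi^3}\int_0^2\beta_2(\sigma)\sin\sigma\,d\sigma+O(\varepsilon),$$

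which is negative for small $\varepsilon$.

Fix such an $\varepsilon$. Replacing $\rho$ by $c\rho$ multiplies $\lambda$ by $c^2$. Choose $c>0$ with $c^2\lambda=-m\gamma$. Then (21) holds with $V=0$. ∎

**Remark.** For resonant $\rho$ with $m<\frac13\int|x|^2\rho^2dx$, Theorem 1(b) describes all limit states. We do not claim convergence to a single periodic orbit in that case.

## References

[A] *On global attraction to solitons for 3D Maxwell–Lorentz equations*, arXiv:2308.03611.

[AK] W. Appel, M. Kiessling, *Mass and spin renormalization in Lorentz electrodynamics*, Ann. Phys. 289 (2001); arXiv:math-ph/0009003.

[B] *On soliton asymptotics for Maxwell–Lorentz equations with rotating particle*, arXiv:2609.25391.

[BW] D. Bohm, M. Weinstein, *The self-oscillations of a charged particle*, Phys. Rev. 74 (1948).

[C] P. J. Cohen, *On a conjecture of Littlewood and idempotent measures*, Amer. J. Math. 82 (1960).

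[Ge] P. Germain, *Finite energy scattering for the Lorentz–Maxwell equation*, Ann. Henri Poincaré 9 (2008); arXiv:0806.4153.

[Go] G. H. Goedecke, *Classically radiationless motions and possible implications for quantum theory*, Phys. Rev. 135 (1964).

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[IKM] V. Imaikin, A. Komech, N. Mauser, *Soliton-type asymptotics for the coupled Maxwell–Lorentz equations*, Ann. Henri Poincaré 5 (2004).

[IKS1] V. Imaikin, A. Komech, H. Spohn, *Soliton-type asymptotics and scattering for a charge coupled to the Maxwell field*, Russ. J. Math. Phys. 9 (2002).

[IKS2] V. Imaikin, A. Komech, H. Spohn, *Scattering asymptotics for a charged particle coupled to the Maxwell field*, J. Math. Phys. 52 (2011); arXiv:0807.1972.

[KK] A. Komech, E. Kopylova, *Attractors of Hamilton nonlinear partial differential equations*, arXiv:1907.06998.

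[KL] M. Kolountzakis, J. Lagarias, *Structure of tilings of the line by a function*, Duke Math. J. 82 (1996).

[KS] A. Komech, H. Spohn, *Long-time asymptotics for the coupled Maxwell–Lorentz equations*, Comm. PDE 25 (2000).

[KSK] A. Komech, H. Spohn, M. Kunze, *Long-time asymptotics for a classical particle interacting with a scalar wave field*, Comm. PDE 22 (1997).

[Ku1] M. Kunze, *Instability of the periodic motion of a particle interacting with a scalar wave field*, Comm. Math. Phys. 195 (1998).

[Ku2] M. Kunze, *On the absence of radiationless motion for a rotating classical charge*, Adv. Math. 223 (2010).

[L] C. Lech, *A note on recurring series*, Ark. Mat. 2 (1953).

[LP] P. Lax, R. Phillips, *Scattering Theory*, Academic Press, 1967.

[LW] I. Lasiecka, J. T. Webster, *Feedback stabilization of a fluttering panel in an inviscid subsonic potential flow*, SIAM J. Math. Anal. 48 (2016).

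[M] Y. Meyer, *Nombres de Pisot, nombres de Salem et analyse harmonique*, Lecture Notes in Math. 117, 1970.

[P] P. Pearle, *When can a classical electron accelerate without radiating?*, Found. Phys. 8 (1978).

[R] H. P. Rosenthal, *Projections onto translation-invariant subspaces of $L^p(G)$*, Mem. Amer. Math. Soc. 63 (1966).

[Sc] G. A. Schott, *The electromagnetic field of a moving uniformly and rigidly electrified sphere and its radiationless orbits*, Phil. Mag. 15 (1933).

[Sp] H. Spohn, *Dynamics of Charged Particles and Their Radiation Field*, Cambridge University Press, 2004.

[W] C. H. Wilcox, *A generalization of theorems of Rellich and Atkinson*, Proc. Amer. Math. Soc. 7 (1956).
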